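\documentclass[a4paper, 10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, hyperref}
\hypersetup{hidelinks}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\y}{\mathsf y}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}

\begin{document}

\title[The Davenport constant away from small primes]{The Davenport constant of groups \\ whose order has no small prime divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Davenport constant of a finite abelian group $G = C_{n_1} \oplus \ldots \oplus C_{n_r}$, where $1 < n_1 \mid \ldots \mid n_r$, is at least $\mathsf D^*(G) = 1+\sum_{i=1}^r (n_i-1)$. We prove that it equals $\mathsf D^*(G)$ whenever all prime divisors of $|G|$ exceed a bound depending only on the rank. In particular, the conjecture that equality holds in rank three is true away from finitely many primes. For the same groups, every minimal zero-sum sequence of maximal length has terms of order $\exp(G)$, and the orders of all its terms are multiples of $n_1$.
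\end{abstract}

\maketitle

\section{Introduction}

Consider a finite abelian group $G = C_{n_1} \oplus \ldots \oplus C_{n_r}$, where $1 < n_1 \mid \ldots \mid n_r$. Its Davenport constant $\mathsf D(G)$ is the least $\ell$ such that any $\ell$ elements of $G$, repetitions allowed, have a nonempty subsequence with sum zero. Taking $n_i-1$ copies of a generator of each summand, one sees that
\[
\mathsf D(G) \ge \mathsf D^*(G) := 1 + \sum_{i=1}^r (n_i-1) \,.
\]
The basic problem on $\mathsf D(G)$ is to decide when equality holds. Kruyswijk and Olson \cite{Ol69} proved it for $p$-groups and in rank at most two. In rank three it is conjectured, but known only for special families (e.g., \cite{Em69, Ga00, Bh-SP07}). The most recent ones, due to Pop, Rad, and \c{T}urca\c{s} \cite{Po-Ra-Tu26}, are the groups $C_{mp^a} \oplus C_{mp^b} \oplus C_{mp^c}$ with $m \in \{2,3,4\}$ and $p$ prime. From rank four on, equality can fail even if all $n_i$ are large. It fails for $C_n^3 \oplus C_{2n}$ with $n \ge 3$ odd \cite{Ge-Sc92}, and Wang \cite{Wa26} showed that $\mathsf D(G) - \mathsf D^*(G) \ge m$ for $G = C_m \oplus C_{3m}^3 \oplus C_{6m}$.

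Much more is known for the groups $C_n^r$. Girard \cite{Gi18} proved that $\mathsf D(C_n^r) \sim rn$ for fixed $r$. Gao, Geroldinger, Wang, and Zeng \cite{GGWZ26} proved that $\mathsf D(C_n^r) = \mathsf D^*(C_n^r)$ if $n$ is large in terms of $r$, and that this equality fails if $n>1$ is not a prime power and $r$ is large in terms of $n$.

Our main result puts no restriction on the shape of the group. It says that, in each rank, finitely many primes are responsible for all failures of the equality.

\begin{theorem}\label{main}
For every $r \in \N$ there is a constant $p_0(r)$ such that
\[
\mathsf D(G) = \mathsf D^*(G)
\]
for every finite abelian group $G$ of rank at most $r$ whose order has no prime divisor below $p_0(r)$.
\end{theorem}

If groups of rank $r$ are parametrized by $(n_1, n_2/n_1, \ldots, n_r/n_{r-1}) \in \N^r$, then Theorem \ref{main} covers a set of positive density. To our knowledge, all families known before have density zero, already for $r=3$. The examples above show that $p_0(r)$ has to grow with $r$, and that for $r \ge 4$ the hypothesis cannot be replaced by the assumption that $n_1$ is large. For $G = C_n^r$ the assertion is contained in \cite{GGWZ26}, whose results we do not use. Our proof gives no explicit value of $p_0(r)$, and it leaves the rank three conjecture open for groups whose order has a small prime divisor.

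Theorem \ref{main} is proved by induction, together with a description of the elements that are not subsums of a long zero-sum free sequence. For $p$-groups such a description comes from Olson's group algebra argument. It turns out to survive in the presence of arbitrarily many large primes. We write $\Sigma_0(S)$ for the set of all subsums of $S$, including the empty sum.

\begin{theorem}\label{poly}
For all $r, \Delta \in \N$ there is a constant $p_0(r,\Delta)$ with the following property. Let $G$ be a nontrivial finite abelian group of rank at most $r$ whose order has no prime divisor below $p_0(r,\Delta)$, and let $p$ be a prime dividing its smallest invariant factor $n_1$. For every zero-sum free sequence $S$ over $G$ of length $\mathsf D^*(G)-1-\delta$, where $0 \le \delta \le \Delta$, there is a polynomial $P$ of degree at most $\delta$ on the $\F_p$-vector space $G/pG$ such that
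\[
P(0)=1 \qquad \text{and} \qquad P(g+pG)=0 \quad \text{for every } g \in G \setminus \Sigma_0(S) \,.
\]
\end{theorem}

Next we turn to minimal zero-sum sequences of length $\mathsf D(G)$. It was conjectured that each of them has a term of order $\exp(G)$, and that the order of each term is divisible by $n_1$ (see \cite{Gi10}). Geroldinger, Qu, and Wang \cite{Ge-Qu-Wa26} refuted both conjectures with groups of the form $C_2^r \oplus G_0$. Here too, in a given rank, counterexamples need a small prime.

\begin{theorem}\label{orders}
Let $G = C_{n_1} \oplus \ldots \oplus C_{n_r}$ with $1 < n_1 \mid \ldots \mid n_r$, and suppose that all prime divisors of $|G|$ are sufficiently large in terms of $r$. Let $S$ be a minimal zero-sum sequence over $G$ of length $\mathsf D(G)$.
\begin{enumerate}
\item $n_1$ divides the order of every term of $S$.
\item At least $\exp(G)/2$ terms of $S$ have order $\exp(G)$.
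\end{enumerate}
\end{theorem}

We sketch the proof of Theorems \ref{main} and \ref{poly}. Removing short subsequences with sum in $pG$ leaves $O_r(p)$ terms, by a theorem of Alon and Dubiner. The induction hypothesis for $pG$ gives a polynomial of bounded degree over some field $\F_q$ which is nonzero at the empty sum but vanishes at all other subsums of the remaining terms that lie in $pG$. Linear conditions of this kind were used by van Emde Boas \cite{Em69}, and polynomials of higher degree appear as separators in \cite{Po-Ra-Tu26}. Olson's argument applies if $q=p$. The new step, Proposition \ref{transfer}, replaces a polynomial in characteristic $q \ne p$ by a function in characteristic $p$ of exactly the degree which that argument needs. Its main tool is a Fermat quotient adapted to an arrangement of subspaces.

Section \ref{sec:prelim} contains notation and auxiliary results. Theorems \ref{main} and \ref{poly} are proved in Section \ref{sec:main}, and Theorem \ref{orders} is proved in Section \ref{sec:orders}.

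\section{Background and some Lemmas}\label{sec:prelim}

For integers $a, b$ we set $[a,b] = \{x \in \Z \colon a \le x \le b\}$. We regard a sequence $S$ over $G$ as a finite set of terms, each carrying an element of $G$. Thus subsequences are subsets $Y \subseteq S$, and $\sigma(Y)$ denotes the sum of $Y$. More generally, for a map $\pi$ from $S$ to an abelian group we write $\pi(Y) = \sum_{g \in Y} \pi(g)$. The sequence $S$ is {\it zero-sum free} if $\sigma(Y) \ne 0$ for all nonempty $Y \subseteq S$. The maximal length of such a sequence is $\mathsf d(G) = \mathsf D(G)-1$, and we put $\mathsf d^*(G) = \mathsf D^*(G)-1$.

\begin{lemma}[Alon and Dubiner \cite{Al-Du95}]\label{AD}
For every $r \in \N$ there is $c_r \in \N$ such that, for all $n \in \N$, every sequence of at least $c_r n$ terms over $C_n^r$ has a nonempty zero-sum subsequence of length at most $n$.
\end{lemma}

Let $S$ be a finite set and $2^S$ its power set. Every function $f \colon 2^S \to \F_p$ is a unique multilinear polynomial in the indicator variables of the elements of $S$. We call the degree of this polynomial the {\it degree} of $f$, with $\deg 0 = -\infty$. The degree of a vector-valued function is the largest degree of a coordinate. Degrees are subadditive under multiplication, and
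\begin{equation}\label{alt}
\sum_{Y \subseteq S} (-1)^{|Y|} f(Y) = 0 \qquad \text{if } \deg f < |S| \,.
\end{equation}
If a rational polynomial of degree at most $d$ in the indicator variables takes integer values on $2^S$, then its multilinear form has integer coefficients. Hence its reduction modulo $p$ has degree at most $d$.

We need two partitions of unity.

\begin{lemma}\label{unity}
Let $p$ be a prime.
\begin{enumerate}
\item Let $Z_1, \ldots, Z_n$ be affine subspaces of $\F_p^m$. There are finitely many polynomials $\phi_\nu$ of degree at most $n$ and points $z_\nu \in \F_p^m$, their number being bounded in terms of $n$, such that $\sum_\nu \phi_\nu = 1$ and $\phi_\nu$ restricts to the zero polynomial on every $Z_i$ with $z_\nu \notin Z_i$.

\item Let $C$ be a finite set, let $\ell \in \N$ with $2\ell < |C|$, and let $\mathcal P$ be the set of all $D \subseteq C$ with $|D| \le \ell$ or $|C \setminus D| \le \ell$. There are functions $\psi_D \colon 2^C \to \F_p$, for $D \in \mathcal P$, of degree at most $3\ell+1$ such that $\sum_D \psi_D = 1$ and $\psi_D(D')=0$ for all $D' \in \mathcal P \setminus \{D\}$.
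\end{enumerate}
\end{lemma}

\begin{proof}
1. If the $Z_i$ have a common point, take that point and the polynomial $1$. Otherwise linear algebra gives $1 = \lambda_1 + \ldots + \lambda_n$, where $\lambda_i$ is affine linear and vanishes on $Z_i$. Multiply each $\lambda_i$ by a partition for the other $n-1$ subspaces, which exists by induction.

2. By M\"obius inversion, every function on the sets of size at most $\ell$ is the restriction of a function of degree at most $\ell$. The same holds for their complements. The majority function on $2\ell+1$ fixed elements of $C$ tells these two kinds of sets apart. Thus the indicator of $D$ on $\mathcal P$ extends to a function $\psi_D$ of degree at most $3\ell+1$. Finally, replace $\psi_\emptyset$ by $1 - \sum_{D \ne \emptyset} \psi_D$.
\end{proof}

The proof of the next lemma adapts an argument from the regularity bounds of Conca and Herzog \cite{Co-He03} and of Derksen and Sidman \cite{De-Si04}.

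\begin{lemma}\label{socle}
Let $\mathcal O$ be a polynomial ring in $m \ge 1$ variables over a field, with homogeneous maximal ideal $\mathfrak m$. Let $I_1, \ldots, I_n$ be ideals generated by linear forms, and let $W_1, \ldots, W_n$ be subspaces of a finite-dimensional vector space $W$. For $K \in \N_0^n$ consider the graded module
\[
\mathcal C_K = (\mathcal O \otimes W) \Big/ \sum_{j=1}^n I_j^{K_j} \otimes W_j \,.
\]
If $\gamma \in \mathcal C_K$ is homogeneous of degree at least $|K| = K_1 + \ldots + K_n$ and is annihilated by a power of $\mathfrak m$, then $\gamma = 0$.
\end{lemma}

\begin{proof}
We may assume that the field is infinite, and we use induction on $m+|K|$. If the ideals $I_j$ with $K_j>0$ do not generate $\mathfrak m$, then, in suitable coordinates, some variable does not occur in their generators. This variable is a non-zero-divisor on $\mathcal C_K$, and we are done. So suppose that they generate $\mathfrak m$. In particular, $|K| \ge 1$.

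Choose a nonzero linear form $x$ outside all associated primes of $\mathcal C_K$ other than $\mathfrak m$. The module $\mathcal C_K/x\mathcal C_K$ has the same form, with $m-1$ variables. The image of $\gamma$ in it is zero, by induction if $m \ge 2$, and because $\deg \gamma \ge 1$ if $m=1$. Thus $\gamma = x\gamma'$ with $\deg \gamma' \ge |K|-1$, and by the choice of $x$ a power of $\mathfrak m$ annihilates $\gamma'$.

Let $K_j>0$, and let $K'$ arise from $K$ by lowering $K_j$ by one. By induction, $\gamma'$ lies in the kernel of $\mathcal C_K \to \mathcal C_{K'}$, and this kernel is annihilated by $I_j$. It follows that $\mathfrak m \gamma' = 0$, whence $\gamma = 0$.
\end{proof}

For a subspace $R \le \Q^m$, let $R^\perp$ be the group of integral linear forms vanishing on $R$, and let $\overline R \le \F_p^m$ be their common zero set modulo $p$. Choose linear coordinates $(X',X'')$ on $\F_p^m$ in which $\overline R$ is given by $X''=0$. The degree of a polynomial in the variables $X'$ will be called its {\it degree along} $\overline R$. It is independent of the choice of coordinates, and it does not increase under translations or on passing to a homogeneous component.

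The Fermat quotient $(u-u^p)/p$ has degree $p$ and is congruent to $u/p$ if $p \mid u$. We construct a vector-valued version that respects given subspaces to high order.

\begin{lemma}\label{fermat}
Let $R_1, \ldots, R_n$ be subspaces of $\Q^m$, not necessarily distinct. For every sufficiently large prime $p$ and all integers $K_1, \ldots, K_n \ge 2$ with $K_1 + \ldots + K_n \le p$, there is an integer-valued polynomial map $s \in \Q[X_1, \ldots, X_m]^m$ of degree at most $p$ with the following properties for all $j \in [1,n]$ and $\chi \in R_j^\perp$.
\begin{enumerate}
\item If $u \in \Z^m$ reduces to an element of $\overline{R_j}$, then $\chi(s(u)) \equiv \chi(u)/p \pmod p$.
\item For every $z \in \Z^m$, the map $e = s(X)-s(X-z)$ has integer coefficients, and the reduction of $\chi(e)$ modulo $p$ has degree at most $p-K_j$ along $\overline{R_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
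Let $M$ be the module of linear forms in $X_1, \ldots, X_m$ over $\Z/p^2\Z$, let $M_j \le M$ be the image of $R_j^\perp$, and let $I_j$ be the ideal of $\Sym M$ generated by $M_j$. If $p$ is large, then every sum of some of the $M_j$ is a direct summand of $M$. The map $\chi \mapsto \chi^p$ is linear modulo $p$. By a {\it lift} we mean a linear map $\theta \colon M \to \Sym^p M$ with $\theta(\chi) \equiv \chi^p \pmod p$ for all $\chi$.

We claim that there is a lift with $\theta(M_j) \subseteq I_j^{K_j}$ for all $j$. We prove this for every free module $M$ with such a family of submodules and for all $K \in \N_0^n$ with $|K| \le p$, by induction on $|K|$ plus the rank of $M$. We may assume that $M \ne 0$ and that all $K_j$ are positive. If $M' = \sum_j M_j$ is a proper submodule, then we apply the induction hypothesis to $M'$ and take any lift on a complement. So let $M'=M$.

Let bars denote reduction modulo $p$, put $\mathcal O = \Sym \overline M$, and start with any lift $\theta$. The module $\Sym M/I_j^{K_j}$ is free over $\Z/p^2\Z$, and $\chi^p \in I_j^{K_j}$ for $\chi \in M_j$. Hence the map $M_j \to \Sym M/I_j^{K_j}$ induced by $\theta$ has the form $p\gamma_j$, with a unique $\gamma_j \in \Hom(\overline{M_j}, \mathcal O/\overline{I_j}{}^{K_j})$. The other lifts are $\theta + p\eta$, where $\eta \in \Hom(\overline M, \mathcal O)$ is homogeneous of degree $p$, and this change adds the restriction of $\eta$ to each $\gamma_j$. So the required lift exists if and only if the class $\gamma$ of $(\gamma_j)_j$ vanishes in the cokernel of
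\[
\Hom(\overline M, \mathcal O) \longrightarrow \bigoplus_{j=1}^n \Hom\big(\overline{M_j}, \mathcal O/\overline{I_j}{}^{K_j}\big) \,.
\]
This cokernel is the module $\mathcal C_K$ of Lemma \ref{socle}, where $W$ is the cokernel of $\overline M{}^* \to \bigoplus_j \overline{M_j}{}^*$ and $W_j$ is the image of $\overline{M_j}{}^*$. By induction, $\gamma$ becomes zero when any $K_j$ is lowered by one. Thus it is annihilated by every $\overline{I_j}$, and so by $\mathfrak m$. Since $\gamma$ has degree $p \ge |K|$, Lemma \ref{socle} gives $\gamma=0$. This proves the claim.

Let $\Phi \in \Z[X_1, \ldots, X_m]^m$ be homogeneous of degree $p$ and congruent to $(\theta(X_1), \ldots, \theta(X_m))$ modulo $p^2$. We set
\[
s = \big(X - \Phi(X)\big)/p \,.
\]
Since $\Phi \equiv (X_1^p, \ldots, X_m^p) \pmod p$, the map $s$ is integer-valued, and all coefficients of $pe = z - \Phi(X) + \Phi(X-z)$ are divisible by $p$. Let $\chi \in R_j^\perp$, so that $\chi(\Phi)$ lies in $I_j^{K_j}$ modulo $p^2$. For $u$ as in Part 1, the inequality $K_j \ge 2$ yields $p^2 \mid \chi(\Phi(u))$, as required. Finally, choose integral coordinates $(X',X'')$ in which $X''$ is a basis of $R_j^\perp$. Modulo $p^2$, the polynomial $\chi(\Phi)$ has degree at most $p-K_j$ in $X'$. Hence so has $p\chi(e)$, and Part 2 follows.
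\end{proof}

\smallskip
To avoid long hierarchies of constants, we shall work in an ultraproduct over $\N$ (see \cite{Go98}). Sets and maps that are ultraproducts of ordinary ones are called {\it internal}. First-order statements transfer to them, and countably many internal sets with the finite intersection property have a common element ({\it saturation}). The symbols $\N, \Z, \Q$ and the word ``finite'' keep their standard meaning, and ${}^*\Z$ is the ultrapower of $\Z$. If $p \in {}^*\Z$ is an infinite prime, then the internal field $\F_p$ contains $\Q$, and $\overline R = R \otimes_\Q \F_p$ for every $R \le \Q^m$. We write $k = o(p)$ if $|k| \le p/n$ for all $n \in \N$. An internal set is {\it small} if it has $o(p)$ elements, and {\it large} otherwise.

The last lemma is a version of the expansion argument in \cite{Al-Du95}.

\begin{lemma}\label{swaps}
Let $p$ be an infinite prime, let $v+V$ be an affine subspace of $\F_p^r$, and let $\pi \colon C \to v+V$ be an internal map under which every proper affine subspace has a small preimage. Let $C^-, C^+ \subseteq C$ be disjoint and large. Then there is a small family of disjoint pairs $(g^-,g^+) \in C^- \times C^+$ such that every element of $V$ is a subsum of the differences $\pi(g^+)-\pi(g^-)$.
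\end{lemma}

\begin{proof}
We may assume that $k = \dim V \ge 1$. It suffices to find a small family with more than $p^k/2$ subsums. Indeed, we can then repeat the construction on the unused elements, and two subsets of $V$ of that size have sumset $V$.

We choose pairs greedily. Let $A$ be the current set of subsums, starting with $A = \{0\}$, and let $D$ be the set of differences of pairs of unused elements. We continue as long as $|A| \le p^k/2$ and at most half of each of $C^-, C^+$ has been used. By hypothesis, every nonzero linear form on $V$ takes infinitely many values on $D$. In particular, $D$ spans $V$. Put $\partial(d) = |(A+d) \setminus A|$, choose a pair whose difference maximizes $\partial$ on $D$, and write this maximum as $|A|/(4h)$. The step multiplies $|A|$ by $1+1/(4h)$.

Let $H$ be the set of sums of at most $h$ elements of $D$, with repetition. Since $\partial$ is subadditive, $|A \cap (A+d)| \ge \frac34 |A|$ for all $d \in H$. Summing over $d$, and using a basis contained in $D$, we obtain
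\begin{equation}\label{growth}
\min\{p, h/k\}^k \le |H| \le \tfrac43 |A| \,, \qquad \text{whence} \qquad h \le 2k|A|^{1/k} \,.
\end{equation}

Assume that $h \ne o(p)$. Then the densities $\alpha$ of $A$ and $\alpha'$ of $H$ in $V$ are not infinitesimal. With Fourier coefficients normalized as averages,
\[
\tfrac34 \alpha\alpha' \le \sum_{\chi} |\widehat{\mathbf 1_A}(\chi)|^2 \, |\widehat{\mathbf 1_H}(\chi)| \,,
\]
where $\chi$ runs over the linear forms on $V$. The zero form contributes at most $\alpha\alpha'/2$. By Cauchy--Schwarz and Parseval, some $\chi \ne 0$ satisfies $|\widehat{\mathbf 1_A}(\chi)| \ge \sqrt{\alpha\alpha'}/4$. For $d \in D$ we have
\[
|e^{2\pi \mathrm i \chi(d)/p}-1| \, |\widehat{\mathbf 1_A}(\chi)| \le 2\partial(d)/p^k \le 1/h \,.
\]
So $\chi$ takes only finitely many values on $D$, a contradiction.

Thus the largest value $h_0$ of $h$ during the process is $o(p)$. By \eqref{growth}, the number of steps with $2^{-j-1} < |A|/p^k \le 2^{-j}$ is at most a finite multiple of $1+\min\{h_0, 2^{-j/k}p\}$. The sum over $j \le k\log_2 p$ is $o(p)$. Therefore the process stops after $o(p)$ steps, with $|A| > p^k/2$.
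\end{proof}

\section{Proof of Theorems \ref{main} and \ref{poly}}\label{sec:main}

Both theorems rest on the following change of characteristic. A polynomial of negative degree is zero, so its conclusion includes the inequality $\delta \ge 0$.

\begin{proposition}\label{transfer}
Let $r, c \in \N$, and let $p \ne q$ be primes that are sufficiently large in terms of $r$ and $c$. Let $t \in [0,c]$, and let $S$ be a set with
\[
|S| \le cp \qquad \text{and} \qquad \delta := r(p-1)+tp-|S| \le c \,.
\]
Let $\pi \colon S \to \F_p^r$ and $\beta \colon S \to \F_q^r$ be maps, and let $Q \in \F_q[X_1, \ldots, X_r]$ have degree at most $t$. Suppose that $Q(0)=1$, and that $Q(\beta(Y))=0$ for every nonempty $Y \subseteq S$ with $\pi(Y)=0$.

Then there is $P \in \F_p[X_1, \ldots, X_r]$ of degree at most $\delta$ with $P(0)=1$ and the following property. If $x \in \F_p^r$ and $a \in \F_q^r$ satisfy $Q(a+\beta(Y))=0$ for all $Y \subseteq S$ with $\pi(Y)=x$, then $P(x)=0$.
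\end{proposition}

\begin{proof}
By taking an ultraproduct of counterexamples, we see that it suffices to prove the assertion for internal data with $p$ and $q$ infinite. Then $t$ is finite, and both $\F_p$ and $\F_q$ contain $\Q$.

\medskip
\noindent
{\bf Step 1.} {\it Homogeneous classes.}
The decomposition in this step is a simple relative of the one used by Zakharov \cite{Za20}. Call a large set $C \subseteq S$ {\it homogeneous} if $\pi$ and $\beta$ map its elements into affine subspaces all of whose proper affine subspaces have small preimages in $C$. Every large set contains a homogeneous one, as we see by minimizing the sum of the two dimensions. A maximal family of disjoint homogeneous sets is finite or countable, because $|S| \le cp$. Let $C_1, C_2, \ldots$ be such a family, and let $v_j+V_j \subseteq \F_p^r$ and $b_j+E_j \subseteq \F_q^r$ be the affine subspaces belonging to $C_j$. For every $n \in \N$, finitely many of the $C_j$ cover all but at most $p/n$ elements of $S$. Otherwise saturation would give a large set disjoint from all of them.

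Put $b(u) = \sum_j u_j b_j$ for finite vectors $u$ with entries in $\Q$, ${}^*\Z$, or $\F_q$. For a finite set $F$ of indices, consider the internal lattice
\[
\Lambda_F = \Big\{ \rho \in {}^*\Z^F \colon \sum_{j \in F} \rho_j v_j \in \sum_{j \in F} V_j \Big\} \supseteq p \, {}^*\Z^F \,.
\]
Let $N_F \le \Q^F$ be the common kernel of those linear forms with coefficients in $\Z$ whose values on $\Lambda_F$ are all divisible by $p$. Let $E_F \le \F_q^r$ be the $\F_q$-span of $b(N_F)$ and of the $E_j$ with $j \in F$. Extending vectors by zeros, we have $N_F \le N_{F'}$ and $E_F \le E_{F'}$ for $F \subseteq F'$, and $E_\emptyset = 0$.

\medskip
\noindent
{\bf Step 2.} {\it Choice of parameters and definition of $P$.}
Put $m_0=0$. For $i = 0, \ldots, r$ in turn, set
\[
K_i = \Big\lfloor \frac{p}{2^{m_i+1}(r+1)} \Big\rfloor \,, \quad \text{and choose } m_{i+1} \ge m_i \text{ with } \ \Big| S \setminus \bigcup_{j \le m_{i+1}} C_j \Big| \le \frac{K_i}{4} \,.
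\]
Then $K_0 \ge \ldots \ge K_r$, and $K_r \ne o(p)$. Let $m = m_{r+1}$, $B = C_1 \cup \ldots \cup C_m$, and $T = S \setminus B$. Choose a positive integer $\ell \ne o(p)$ with $m(3\ell+1) \le K_r/8$ and $2\ell < |C_j|$ for all $j \in [1,m]$. For $Y \subseteq B$ and $F \subseteq [1,m]$ we define
\begin{gather*}
\y(Y) = \big(|Y \cap C_j|\big)_{j \in [1,m]} \,, \qquad F(Y) = \{ j \in [1,m] \colon \ell < |Y \cap C_j| < |C_j|-\ell \} \,, \\
R_F = \{ u \in \Q^m \colon b(u) \in E_F \} \supseteq N_F \,.
\end{gather*}
If $Y, Y' \subseteq B$ agree outside $\bigcup_{j \in F} C_j$ and $\pi(Y) = \pi(Y')$, then $\y(Y)-\y(Y') \in \Lambda_F$. By the definition of $N_F$, it follows that
\begin{equation}\label{coset}
\y(Y) - \y(Y') \bmod p \ \in \ \overline{N_F} \subseteq \overline{R_F} \,.
\end{equation}

We apply Lemma \ref{fermat} to the following finite list of subspaces. For each $i \in [0,r]$ and each $F \subseteq [1,m_i]$ we take $R_F$ with the integer $K_i$. In addition, for each $F \subseteq [1,m]$ we take $R_F$ with the integer $2$. These integers add up to at most $p/2 + 2^{m+1} \le p$. Let $s$ be the resulting map. From now on its values are reduced modulo $p$.

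Fix a $\Q$-linear map $\tau \colon \F_q \to \Q$ with $\tau(1)=1$. It is not internal, and we only apply it to finitely many elements at a time. For $a \in \F_q^r$, let $Q_a \in \Q[U_1, \ldots, U_m]$ be obtained by applying $\tau$ to the coefficients of $Q(a + p \, b(U))$. Thus
\begin{equation}\label{Qa}
Q_a(u) = \tau\big( Q(a + p \, b(u)) \big) \qquad \text{for all } u \in \Q^m \,.
\end{equation}
The polynomial $Q_a$ has degree at most $t$, and its homogeneous component $L$ of degree $t$ does not depend on $a$. We regard $Q_a$ and $L$ as polynomials over $\F_p$. The function
\[
\Omega \colon 2^B \to \F_p \,, \qquad \Omega(Y) = L\big(s(\y(Y))\big) \,,
\]
is internal and has degree at most $tp$. We set
\[
P(X) = \sum_{Y \subseteq S} (-1)^{|Y|} \, \Omega(Y \cap B) \prod_{k=1}^r \Big( 1 - \big(\pi(Y)_k - X_k\big)^{p-1} \Big) \,.
\]
The coefficient of a monomial of degree $d$ in $P$ is the alternating sum of a function of degree at most $tp + r(p-1) - d$. So \eqref{alt} shows that $\deg P \le \delta$. Moreover,
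\begin{equation}\label{P}
P(x) = \sum_{T' \subseteq T} (-1)^{|T'|} \sum_{\substack{Y \subseteq B \\ \pi(Y) = x - \pi(T')}} (-1)^{|Y|} \, \Omega(Y) \qquad \text{for all } x \in \F_p^r \,.
\end{equation}

Call a pair $(x,a) \in \F_p^r \times \F_q^r$ {\it admissible} if $Q(a+\beta(Y))=0$ for all nonempty $Y \subseteq B$ with $\pi(Y)=x$, and if $Q(a) \in \{0,1\}$ in case $x=0$. For such a pair and $Y \subseteq B$ with $\pi(Y)=x$, let $\varepsilon(Y) \in \{0,1\} \subseteq \Z$ be the value of $Q(a+\beta(Y))$. We are going to prove that
\begin{equation}\label{goal}
\sum_{\substack{Y \subseteq B \\ \pi(Y)=x}} (-1)^{|Y|} \, \Omega(Y) = \sum_{\substack{Y \subseteq B \\ \pi(Y)=x}} (-1)^{|Y|} \, \varepsilon(Y) \qquad \text{in } \F_p \,.
\end{equation}
This implies the proposition. Indeed, let $(x,a)$ be either $(0,0)$ or a pair as in its last sentence. Then $(x-\pi(T'), a+\beta(T'))$ is admissible for every $T' \subseteq T$, and \eqref{goal} evaluates the inner sums in \eqref{P}. In the first case only $T' = Y = \emptyset$ contributes, so $P(0)=1$. In the second case nothing contributes, so $P(x)=0$.

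For the rest of the proof we fix an admissible pair $(x,a)$.

\medskip
\noindent
{\bf Step 3.} {\it Moving a subsequence.}

\smallskip
\noindent
{\bf A1.} {\it If $Y \subseteq B$, $\pi(Y)=x$, and $F = F(Y)$, then $Q$ takes the constant value $\varepsilon(Y)$ on $a+\beta(Y)+E_F$.}

\begin{proof}[Proof of {\bf A1}]
This is clear if $F = \emptyset$, so let $F \ne \emptyset$. Then $Y$ is large and $\varepsilon(Y)=0$. An {\it exchange} is a pair of small sets $Y^- \subseteq Y$ and $Y^+ \subseteq B \setminus Y$. It has $\pi$-value $\pi(Y^+)-\pi(Y^-)$ and $\beta$-value $\beta(Y^+)-\beta(Y^-)$, and we call it {\it neutral} if its $\pi$-value is zero. For a small set $Z$, consider the span of the $\beta$-values of all neutral exchanges avoiding $Z$. Fix $Z$ such that this span $E$ has minimal dimension. It does not change when $Z$ is enlarged by a small set.

Hence there are finitely many pairwise disjoint neutral exchanges whose $\beta$-values form $t$ bases of $E$. Performing any selection of them turns $Y$ into a nonempty set with $\pi$-sum $x$. So the polynomial $f(h) = Q(a+\beta(Y)+h)$ on $E$ vanishes at all subsums of these $t$ bases. Assume that $f \ne 0$, and let $d \le t$ be its degree. The $d$-fold difference of $f$ in the directions $h_1, \ldots, h_d$ is a nonzero multilinear form in $h_1, \ldots, h_d$. But it vanishes whenever $h_k$ belongs to the $k$th basis for all $k$. This contradiction shows that $f=0$.

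It remains to prove that $E_F \le E$. Let $w$ be a linear form on $\F_q^r$ that vanishes on $E$.

Let $j \in F$, and consider exchanges inside $C_j \setminus Z$ with $|Y^-|=|Y^+|$. By Lemma \ref{swaps}, each $v \in V_j$ is the $\pi$-value of such an exchange, and this exchange can be chosen to avoid any given small set. Two exchanges with $\pi$-value $v$ can both be made neutral by the same third exchange. Thus $w$ of the $\beta$-value is a function of $v$ alone. This function $V_j \to \F_q$ is additive. It is internal, because it can be computed from a single family given by Lemma \ref{swaps}. Since $p \ne q$, it is zero. Exchanging single elements, we see that $w \circ \beta$ is constant on $C_j \setminus Z$. As $C_j$ is homogeneous, $w$ vanishes on $E_j$.

Next let $\rho \in \Lambda_F$ have norm $o(p)$. Take an exchange avoiding $Z$ which changes $|Y \cap C_j|$ by $\rho_j$ for each $j \in F$. Its $\pi$-value lies in $\sum_{j \in F} V_j$, so exchanges of the preceding kind make it neutral. Therefore $w(b(\rho))=0$.

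Finally, let $u \in N_F \cap \Z^F$. Take a reduced basis $(\rho^{(k)})_k$ of $\Lambda_F$, with dual basis $(\lambda_k)_k$, so that the products $\|\rho^{(k)}\| \, \|\lambda_k\|$ are bounded in terms of $|F|$ (use \cite[(1.8)]{LLL82} and Hadamard's inequality). The form $p\lambda_k$ has integral coefficients, and its values on $\Lambda_F$ are divisible by $p$. If $\|\rho^{(k)}\| \ne o(p)$, then these coefficients are finite, whence $\lambda_k(u)=0$. So $pu$ is a ${}^*\Z$-linear combination of basis vectors of norm $o(p)$. It follows that $p \, w(b(u)) = 0$, and hence $w(b(u))=0$. Thus $w$ vanishes on $E_F$.
\end{proof}

\medskip
\noindent
{\bf Step 4.} {\it Translating $s$ without changing its terms of high degree.}
A {\it pattern} is an internal set $D \subseteq B$ with $F(D) = \emptyset$. For a pattern $D$ we put
\[
\mathcal Y_D = \{ Y \subseteq B \colon \pi(Y)=x, \ \text{and} \ Y \cap C_j = D \cap C_j \text{ for all } j \notin F(Y) \} \,.
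\]

\smallskip
\noindent
{\bf A2.} {\it For every pattern $D$ and every $z \in {}^*\Z^m$, there is an internal function $s_z \colon 2^B \to \F_p^m$ such that $\deg(s_z - s \circ \y) \le p - \frac23 K_r$ and}
\[
s_z(Y) - s(\y(Y)-z) \in \overline{R_{F(Y)}} \qquad \text{\it for all } Y \in \mathcal Y_D \,.
\]

\begin{proof}[Proof of {\bf A2}]
Let $F \subseteq [1,m]$. The $r+2$ spaces $E_{F \cap [1,m_i]}$, with $i \in [0,r+1]$, form a chain in $\F_q^r$. So there is a least $i \in [0,r]$ with $E_{F \cap [1,m_i]} = E_{F \cap [1,m_{i+1}]}$. We call $i$ the {\it level} of $F$ and put
\[
R^\circ_F = R_{F \cap [1,m_i]} = R_{F \cap [1,m_{i+1}]} \le R_F \,.
\]
For $Y \subseteq B$ let $Y^{(i)} = Y \setminus \bigcup_{j \le m_{i+1}} C_j$. Note that $Y^{(i)}$ determines $Y^{(i')}$ for $i' \ge i$, and that it lies in a fixed set of at most $K_i/4$ elements.

Let $F$ have level $i$ and let $Y \subseteq B$. All sets $Y' \in \mathcal Y_D$ with $F(Y')=F$ and $Y'^{(i)} = Y^{(i)}$ agree outside the classes indexed by $F \cap [1,m_{i+1}]$. By \eqref{coset}, their vectors $\y(Y') \bmod p$ lie in a single coset $Z_F(Y)$ of $\overline{R^\circ_F}$. If there is no such $Y'$, we put $Z_F(Y) = \overline{R^\circ_F}$. In both cases $Z_F(Y)$ depends only on $F$ and $Y^{(i)}$. We say that a polynomial map $f \colon \F_p^m \to \F_p^m$ is {\it tangent} to $Z_F(Y)$ if $\chi(f)$ restricts to the zero polynomial on $Z_F(Y)$ for all $\chi \in (R_F^\circ)^\perp$.

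Put $d_i = p - K_i$, and let $e_{r+1}$ be the reduction of $s(X)-s(X-z)$ modulo $p$. For $i = r, \ldots, 0$ we construct a polynomial map $e_i$, depending on $Y$ only through $Y^{(i)}$, with the following properties.
\begin{itemize}
\item[(i)] $e_i$ is tangent to $Z_F(Y)$ for every $F$ of level at least $i$.
\item[(ii)] If $F$ has level $k$ and $\chi \in (R_F^\circ)^\perp$, then $\chi(e_i)$ has degree at most $d_k + (r+1-i)2^m$ along $\overline{R^\circ_F}$.
\item[(iii)] $\deg(e_{i+1}-e_i) \le d_i + (r+1-i)2^m$.
\end{itemize}
For $i=r+1$, Property (i) is empty and (ii) is Lemma \ref{fermat}.2. Suppose that $e_{i+1}$ is given, and put $d = d_i + (r-i)2^m$. Apply Lemma \ref{unity}.1 to the at most $2^m$ cosets $Z_F(Y)$ for which $F$ has level at least $i$. Expand $e_{i+1}$ in powers of $X - z_\nu$, let $f_\nu$ be the sum of its homogeneous components of degree greater than $d$, and set
\[
e_i = \sum_\nu \phi_\nu f_\nu \,.
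\]
Property (ii) holds, since passing to $f_\nu$ does not increase degrees along a subspace and $\deg \phi_\nu \le 2^m$. Property (iii) follows from $e_{i+1}-e_i = \sum_\nu \phi_\nu (e_{i+1}-f_\nu)$. For (i), let $F$ have level at least $i$ and let $\chi \in (R_F^\circ)^\perp$. The restriction of $\chi(e_{i+1})$ to $Z_F(Y)$ is zero if the level exceeds $i$, and it has degree at most $d$ if the level equals $i$. So $\chi(f_\nu)$ restricts to zero on $Z_F(Y)$ if $z_\nu \in Z_F(Y)$. For all other $\nu$, the factor $\phi_\nu$ restricts to zero. This proves (i).

The construction is internal, and we define
\[
s_z(Y) = s(\y(Y)-z) + e_0(\y(Y)) = s(\y(Y)) - \sum_{i=0}^r (e_{i+1}-e_i)(\y(Y)) \,.
\]
If $Y \in \mathcal Y_D$ and $F = F(Y)$, then $\y(Y) \bmod p$ lies in $Z_F(Y)$. Hence $e_0(\y(Y)) \in \overline{R_F^\circ} \subseteq \overline{R_F}$ by (i). The coefficients of $e_{i+1}-e_i$ are functions of at most $K_i/4$ indicator variables. By (iii), the $i$th summand therefore has degree at most
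\[
p - K_i + (r+1)2^m + K_i/4 \le p - \tfrac23 K_r
\]
as a function on $2^B$.
\end{proof}

\medskip
\noindent
{\bf Step 5.} {\it Changing the characteristic.}

\smallskip
\noindent
{\bf A3.} {\it For every pattern $D$ there is an internal function $\Omega_D \colon 2^B \to \F_p$ such that $\deg(\Omega_D - \Omega) \le tp - K_r/2$ and $\Omega_D(Y) = \varepsilon(Y)$ for all $Y \in \mathcal Y_D$.}

\begin{proof}[Proof of {\bf A3}]
For each $F \subseteq [1,m]$, the vectors $\y(Y) \bmod p$ with $Y \in \mathcal Y_D$ and $F(Y)=F$ lie in one coset of $\overline{R_F}$, by \eqref{coset}. Apply Lemma \ref{unity}.1 to these cosets, and represent the points $z_\nu$ by vectors in $[0,p-1]^m$. We set
\[
a_\nu = a + \beta(D) + b(z_\nu - \y(D)) \qquad \text{and} \qquad \Omega_D(Y) = \sum_\nu \phi_\nu(\y(Y)) \, Q_{a_\nu}\big(s_{z_\nu}(Y)\big) \,.
\]
This is a finite sum of internal functions. Every $Q_{a_\nu}$ has the same component $L$ in degree $t$. So {\bf A2} shows that $Q_{a_\nu} \circ s_{z_\nu} - \Omega$ has degree at most $tp - \frac23 K_r$ (and is zero if $t=0$). Since $\sum_\nu \phi_\nu = 1$ and $\deg \phi_\nu \le 2^m$, the degree bound follows.

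Now let $Y \in \mathcal Y_D$, $F = F(Y)$, and $y = \y(Y)$, and suppose that $\phi_\nu(y) \ne 0$. It suffices to show that $Q_{a_\nu}(s_{z_\nu}(Y)) = \varepsilon(Y)$. The vector $y - z_\nu$ reduces to an element of $\overline{R_F}$, and its entries are at most $cp$ in absolute value. Hence $\chi(y-z_\nu)/p$ is a finite integer for every $\chi \in R_F^\perp$. As $R_F^\perp$ is a direct summand of the group of all integral forms, there is $u_0 \in \Z^m$ with
\[
\chi(u_0) = \chi(y-z_\nu)/p \qquad \text{for all } \chi \in R_F^\perp \,.
\]

We use this first in characteristic $q$. The vector $y - z_\nu - pu_0$ is a ${}^*\Z$-linear combination of a basis of $R_F \cap \Z^m$, so $b$ maps it into $E_F$. Since $Y$ and $D$ agree outside the classes indexed by $F$, we also have $\beta(Y) \equiv \beta(D) + b(y - \y(D))$ modulo $E_F$. Therefore
\[
a_\nu + p \, b(u) \in a + \beta(Y) + E_F \qquad \text{for all } u \in u_0 + R_F \,.
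\]
By {\bf A1} and \eqref{Qa}, the rational polynomial $Q_{a_\nu}$ has the constant value $\varepsilon(Y)$ on $u_0 + R_F$.

This polynomial identity over $\Q$ remains valid over $\F_p$, so $Q_{a_\nu}$ equals $\varepsilon(Y)$ on $u_0 + \overline{R_F}$. By Lemma \ref{fermat}.1, this coset contains $s(y-z_\nu)$, and by {\bf A2} it contains $s_{z_\nu}(Y)$.
\end{proof}

The conclusion of {\bf A3} is an internal property of $D$ and $\Omega_D$. So the functions $\Omega_D$ may be chosen to form an internal family. Apply Lemma \ref{unity}.2 to each class $C_j$, and put
\[
\psi_D(Y) = \prod_{j=1}^m \psi_{D \cap C_j}(Y \cap C_j) \qquad \text{and} \qquad \Omega' = \sum_D \psi_D \, \Omega_D \,,
\]
where $D$ runs over all patterns. We have $\sum_D \psi_D = 1$. If $\pi(Y)=x$ and $\psi_D(Y) \ne 0$, then $Y \in \mathcal Y_D$. Thus $\Omega'(Y) = \varepsilon(Y)$ whenever $\pi(Y)=x$. Furthermore, since $|T| \le K_r/4$ and $\delta \le c$,
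\[
\deg(\Omega'-\Omega) \le tp - \frac{K_r}{2} + m(3\ell+1) < tp - \delta - |T| = |B| - r(p-1) \,.
\]
The indicator function of the condition $\pi(Y)=x$ has degree at most $r(p-1)$. Applying \eqref{alt} to its product with $\Omega'-\Omega$, we obtain \eqref{goal}.
\end{proof}

\medskip
\begin{proof}[Proof of Theorems \ref{main} and \ref{poly}]
Let $c = \max\{c_r, \Delta\}$, with $c_r$ from Lemma \ref{AD}. Choose $p_0 > c$ such that Proposition \ref{transfer} holds for this $c$, all ranks up to $r$, and all distinct primes $p, q \ge p_0$. We consider groups of rank at most $r$ whose order has no prime divisor below $p_0$, and we prove the following statement by induction on $|G|$.

\smallskip
\noindent
$(*)$ {\it If $G$ is nontrivial, $p \mid n_1$ is a prime, and $S$ is zero-sum free over $G$ with $\delta = \mathsf d^*(G)-|S| \le c$, then some polynomial $P$ on $G/pG$ of degree at most $\delta$ satisfies $P(0)=1$ and vanishes on the image of $G \setminus \Sigma_0(S)$.}

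\smallskip
\noindent
As $P \ne 0$ forces $\delta \ge 0$, this gives $\mathsf d(G) = \mathsf d^*(G)$, and both theorems follow.

Let $k$ be the rank of $G$, let $G' = pG$, and let $\pi \colon G \to G/G' = \F_p^k$ be the projection. Then
\[
\mathsf d^*(G) = k(p-1) + p \, \mathsf d^*(G') \,.
\]
By Lemma \ref{AD}, we can remove from $S$ disjoint nonempty subsequences, each of length at most $p$ and with sum in $G'$, until the remainder $S_0$ has at most $cp$ terms. Their sums form a zero-sum free sequence $U$ over $G'$. By induction, $t = \mathsf d^*(G') - |U|$ is nonnegative. Moreover,
\begin{equation}\label{length}
cp \ge |S_0| \ge |S| - p|U| = k(p-1) + tp - \delta \,,
\end{equation}
so $t \le c$, because $\delta < p$. We apply $(*)$ to $U$ and replace the argument of the resulting polynomial by its negative. This gives a prime $q \ge p_0$, a homomorphism $\beta \colon G' \to \F_q^k$, and a polynomial $Q$ of degree at most $t$ such that $Q(0)=1$ and $Q(\beta(h))=0$ for all $h \in G'$ with $-h \notin \Sigma_0(U)$. If $G'$ is trivial, we take $q=p$ and $Q=1$.

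Let $g \in G$ and $Y \subseteq S_0$ with $\sigma(Y) - g \in G'$. If $g - \sigma(Y) \in \Sigma_0(U)$, then $g$ is the sum of a subsequence of $S$ containing $Y$. Consequently,
\begin{equation}\label{vanish}
Q\big(\beta(\sigma(Y)-g)\big) = 0 \quad \text{if } g \notin \Sigma_0(S), \text{ and also if } g=0 \text{ and } Y \ne \emptyset \,.
\end{equation}

\smallskip
\noindent
CASE 1: $q \ne p$.

The formula $\beta(g) = p^{-1}\beta(pg)$ extends $\beta$ to $G$. By \eqref{length} and \eqref{vanish}, Proposition \ref{transfer} applies to $S_0$ and gives a polynomial $P$ of degree at most $\delta$ with $P(0)=1$. For $g \notin \Sigma_0(S)$ we take $x = \pi(g)$ and $a = -\beta(g)$, and obtain $P(\pi(g))=0$.

\smallskip
\noindent
CASE 2: $q = p$.

This is Olson's argument. Choose an epimorphism $\varphi \colon \Z^k \to G$ such that $\pi \circ \varphi$ is reduction modulo $p$. The function $z \mapsto Q(\beta(\varphi(pz)))$ is the reduction of an integral polynomial $\widetilde Q$ of degree at most $t$. The integer-valued polynomial
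\[
f(z) = \widetilde Q\Big( \frac{z_1 - z_1^p}{p}, \ldots, \frac{z_k - z_k^p}{p} \Big) \prod_{j=1}^k \big(1 - z_j^{p-1}\big)
\]
has degree at most $tp + k(p-1)$. Modulo $p$ it equals $Q(\beta(\varphi(z)))$ if $\varphi(z) \in G'$, and zero otherwise. Lift the terms of $S_0$ to $\Z^k$ by a map $\widetilde\sigma$, and put
\[
P(z) = \sum_{Y \subseteq S_0} (-1)^{|Y|} f\big(\widetilde\sigma(Y) - z\big) \,.
\]
This is an $|S_0|$-fold difference, so $\deg P \le \delta < p$ by \eqref{length}. An integer-valued polynomial of degree less than $p$ has $p$-integral coefficients. Thus $P$ reduces to a polynomial on $\F_p^k$, and by \eqref{vanish} it has the required values.
\end{proof}

\section{Proof of Theorem \ref{orders}}\label{sec:orders}

For $k \in \N$ we write $G[k] = \{g \in G \colon kg=0\}$.

\begin{proof}[Proof of Theorem \ref{orders}]
Suppose that $|G|$ has no prime divisor below $p_0 = \max\{p_0(r), \, p_0(r,1), \, 4(r+2c_r)\}$. By Theorem \ref{main}, $|S| = \mathsf D^*(G)$.

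1. Let $g$ be a term of $S$, and let $S'$ be obtained from $S$ by deleting $g$ and one further term. Then $S'$ is zero-sum free of length $\mathsf D^*(G)-2$, and $-g \notin \Sigma_0(S')$ by the minimality of $S$. Let $p$ be a prime divisor of $n_1$. By Theorem \ref{poly}, some polynomial on $G/pG$ takes different values at $0$ and at $-g+pG$, whence $g \notin pG$. So the coordinate of $g$ in some summand $C_{n_i}$ is not divisible by $p$. It follows that the $p$-part of $n_i$, and hence that of $n_1$, divides $\ord(g)$. Since $p$ was arbitrary, $n_1 \mid \ord(g)$.

2. Put $n = \exp(G)$, and let $q$ be the largest prime divisor of $n$. Delete one term of $S$ to get a zero-sum free sequence $S'$ with $|S'| \ge n-1$. To each term of $S'$ of order less than $n$ we assign one prime $p \mid n$ such that the term lies in $G[n/p]$. Let $N_p$ be the number of terms assigned to $p$. Lemma \ref{AD} gives $N_q \le c_r n/q$.

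For $p \ne q$, the exponent of $G[n/p]/G[q]$ divides $n/(pq)$. By Lemma \ref{AD}, the terms assigned to $p$ contain at least $N_p \, pq/n - c_r$ disjoint nonempty subsequences with sum in $G[q]$. Taken over all $p \ne q$, these sums form a zero-sum free sequence over $G[q]$, whose length is at most $\mathsf d(G[q]) < rq$. There are fewer than $q$ such primes $p$, and therefore
\[
\sum_{p \ne q} N_p \, \frac{pq}{n} \le rq + c_r q \,.
\]
Altogether, at most $(r+2c_r)n/p_0 \le n/4$ terms of $S'$ have order less than $n$. So at least $n-1-n/4 \ge n/2$ terms have order $n$.
\end{proof}

\end{document}
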